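\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\mesh}{\mathcal T}
\newcommand{\flux}{\mathcal F}
\newcommand{\vs}{\mathrm v_{\sigma,K}}
\newcommand{\good}{\mathcal G}
\newcommand{\bad}{\mathcal B}
\newcommand{\Av}{\mathcal K}
\newcommand{\err}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\begin{document}

\title[A scheme for steady isothermal flows]{A convergent finite element--finite volume scheme for the steady compressible Navier--Stokes equations: the isothermal case}
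\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We discretize the steady compressible Navier--Stokes equations with the linear law $\rho=p$ by Crouzeix--Raviart elements and upwind finite volumes. The scheme contains no added diffusion of the density, which is only truncated at a level tending to infinity with the refinement. In two and three dimensions, with no-slip boundary conditions and data of any size, we prove that discrete solutions exist and converge, up to a subsequence, to a weak solution. This extends a theorem of Gallou\"et, Herbin and Latch\'e from creeping flows to flows with convection. The main tool is a higher integrability estimate, up to the boundary, for the pressure and the kinetic energy. It also gives the existence of steady isothermal flows in every bounded Lipschitz domain of $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

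We consider the steady flow of a viscous isothermal gas, governed by
\begin{subequations}\label{pb}
\begin{align}
&\Rey\,\dive(\rho\,u\otimes u)-\Delta u-\lambda\nabla\dive u+\nabla p=f+\rho g,\\
&\dive(\rho u)=0,\\
&\rho=p .
\end{align}
\end{subequations}
The unknowns are the density $\rho\ge0$, the velocity $u$ and the pressure $p$. The data are the Reynolds number $\Rey\ge0$, a viscosity ratio $\lambda\ge0$, and two forces $f\in L^2(\Omega)^d$ and $g\in L^\infty(\Omega)^d$. The domain $\Omega\subset\R^d$, $d\in\{2,3\}$, is bounded, connected and Lipschitz; when it has to be meshed, we take it polygonal or polyhedral. The system is completed by
\begin{equation}\label{bc}
u=0\ \text{ on }\partial\Omega,\qquad \int_\Omega\rho=M>0 .
\end{equation}
A law $\rho=Ap$ with $A>0$ reduces to \eqref{pb} on dividing $\rho$ by $A$, which only changes $\Rey$, $g$ and $M$.

For $\Rey=0$, $\lambda=0$ and $g=0$, Gallou\"et, Herbin and Latch\'e \cite[Theorem 6.1]{GHL} proved that a finite element--finite volume scheme with two stabilization terms converges to a weak solution. Our aim is to reach the same conclusion for every $\Rey\ge0$, on the same meshes and without any smallness assumption. This is Theorem \ref{main}. The convection term changes the nature of the problem. The pressure no longer has an $L^2$ bound, and the natural estimates allow the mass and the kinetic energy to concentrate, either on curves or on the boundary. Most of the paper is devoted to excluding these concentrations.

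We keep the unknowns of \cite{GHL} and the upwind mass flux, which preserves the sign of the density. Both stabilization terms are removed. In their place the density is truncated, $\rho=\min(p,R)$, with $R\to\infty$ as the mesh is refined. The truncation has no effect on a discrete solution whose pressure stays below $R$, and it can be omitted when $\Rey=0$ (Remark \ref{stokes}).

The plan is the following. Section \ref{s2} introduces the discrete spaces. Section \ref{s3}, which involves no mesh, contains the estimate that prevents concentrations. The scheme is written in Section \ref{s4}; its solvability and the a priori estimates are the subject of Section \ref{s5}. We pass to the limit in Section \ref{s6}, where we also solve \eqref{pb}--\eqref{bc} in general Lipschitz domains (Corollary \ref{exist}).

Earlier convergence results for steady flows either omit the convection term \cite{GHL,EGHL,AGGLM} or assume $p=\rho^\gamma$ with $\gamma>1$. In three dimensions, the MAC scheme converges for $\gamma>3$ \cite{GHLM}. The widest range known to us is $\gamma>3/2$, obtained by Perrin and Saleh \cite{PeSa} with three stabilization terms, one of which is an artificial pressure. For the continuous problem, the theory of Lions \cite{Lions} has been extended to all $\gamma>1$, by Jiang and Zhou \cite{JZ} in the periodic case and by Plotnikov and Weigant \cite{PW} for the no-slip condition. For $\gamma=1$, existence is known in two dimensions \cite{FSW} and for a class of axisymmetric flows \cite{FJ}, and the possible concentration set in three dimensions is studied in \cite{PlSo}. We know of no earlier convergence theorem for \eqref{pb} with $\Rey>0$, and of no earlier existence theorem for general three-dimensional data.

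\section{Discrete spaces and a preliminary lemma}\label{s2}

Let $\mesh$ be a conforming simplicial mesh of $\Omega$, let $h_K$ be the diameter of the cell $K$, and let $h=\max h_K$. As in \cite{GHL}, the regularity $\theta$ of $\mesh$ is the smallest of the following ratios: the diameter of the ball inscribed in $K$ divided by $h_K$, and $h_L/h_K$ for cells $K,L$ sharing a face. Such cells are called neighbours, and their common face is written $K|L$. We assume $\theta\ge\theta_0>0$. The outward unit normal to $K$ on a face $\sigma$ is $n_{K,\sigma}$, and $|\sigma|h_K$ is comparable to $|K|$.

We write $\|\cdot\|_q$ for the $L^q$ norm, $\fint$ for a mean value, and $X\lesssim Y$ for $X\le CY$. Outside Section \ref{s3}, $C$ depends only on $\Omega$, $\theta_0$ and the data of \eqref{pb}--\eqref{bc}.

The space $L_h$ consists of the piecewise constant functions. The Crouzeix--Raviart space $W_h$ \cite{CR} consists of the piecewise affine vector fields $u$ whose mean value $u_\sigma$ on a face is the same from both sides, and is zero if $\sigma\subset\partial\Omega$. The operators $\nabla_h$ and $\dive_h$ act cell by cell, and $\|u\|_{1,b}=\|\nabla_hu\|_2$. For $\varphi\in H^1(\Omega)$, let $r_h\varphi$ be the piecewise affine function with the same face means as $\varphi$. The operator $r_h$ maps $H^1_0(\Omega)^d$ into $W_h$, and
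\begin{equation}\label{rh}
(\nabla_hr_h\varphi)|_K=\fint_K\nabla\varphi,\qquad \|\varphi-r_h\varphi\|_2\lesssim h\|\nabla\varphi\|_2 .
\end{equation}

With $u\in W_h$ we associate three piecewise constant functions:
\[
\hat u_K=\fint_Ku,\qquad a_K=1+\max_L\|u\|_{L^\infty(L)},\qquad G_K=\max_Lh_L\big|(\nabla_hu)|_L\big| .
\]
The maxima are taken over $K$ and its neighbours. Note that $|u-\hat u|\le G$.

\begin{lemma}\label{comp}
Let $u\in W_h$ and $N=\|u\|_{1,b}$. There is $\tilde u\in H^1_0(\Omega)^d$ such that
\begin{equation}\label{tilde}
\begin{gathered}
\|\nabla\tilde u\|_2+\|\tilde u\|_6+\|u\|_6\lesssim N,\qquad \|a\|_6\lesssim1+N,\\
\|G\|_2+\|u-\tilde u\|_2\lesssim hN,\qquad \|G\|_3+\|u-\tilde u\|_3\lesssim h^{1/2}N .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde u$ be the continuous piecewise affine field obtained by averaging $u$ at the interior vertices, with the value zero at the boundary vertices. The usual estimate for this operator \cite{KP} and the bound on the jumps of $u$ \cite[Lemma 2.2]{GHL} give
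\[
\sum_Kh_K^{-2}\|u-\tilde u\|_{L^2(K)}^2\lesssim\sum_\sigma(\operatorname{diam}\sigma)^{-1}\int_\sigma|[u]|^2\lesssim N^2 .
\]
An affine function $z$ satisfies $\|\nabla z\|_{L^2(K)}+\|z\|_{L^6(K)}\lesssim h_K^{-1}\|z\|_{L^2(K)}$, since $d\le3$. Hence $\|\nabla\tilde u\|_2+\|u-\tilde u\|_6+\|G\|_6\lesssim N$. The remaining bounds follow from the Sobolev inequality, the inequality $|K|\,\|u\|^6_{L^\infty(K)}\lesssim\|u\|^6_{L^6(K)}$, and interpolation between $L^2$ and $L^6$.
\end{proof}

\section{An equi-integrability result}\label{s3}

In this section, a triple $(\rho,p,u)$ is called \emph{admissible} on an open set if
\[
\rho\in L^\infty,\qquad p\in L^2,\qquad 0\le\rho\le p,\qquad u\in (H^1)^d
\]
on that set. The norms of $\rho$ in $L^\infty$ and of $p$ in $L^2$ never enter the estimates. We put
\[
\mu=\rho|u|^2,\qquad \A=\rho\,u\otimes u+pI ,
\]
so that $\A\ge pI$ and $\tr\A=\mu+dp$. We study the equations
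\begin{align}
\dive\A&=\dive S+F,\label{mom}\\
\dive(\rho u)&=\dive j+H,\label{mass}
\end{align}
in the sense of distributions, with $S,j\in L^2$ and $F,H\in L^1$. The matrix $S$ need not be symmetric. If $\chi$ is a cut-off function with values in $[0,1]$, then $(\chi\rho,\chi p,u)$ is admissible and solves the same equations with $(S,F,j,H)$ replaced by
\begin{equation}\label{loc}
\big(\chi S,\ \ \chi F+(\A-S)\nabla\chi,\ \ \chi j,\ \ \chi H+(\rho u-j)\cdot\nabla\chi\big).
\end{equation}

We first treat the whole space. Step 1 below is the known potential estimate of \cite{FGS,PlSo}. It misses the desired bound by a logarithm, and Step 2 supplies the missing gain. That step is a div--curl argument for a positive tensor, in the spirit of Serre \cite{Serre} and of the Radon transform method of \cite{PWR}. A projected determinant estimate with an $L^2$ stress is also used by Liu and Zhang \cite{LZ}, for unsteady flows with $\gamma>9/8$. The commutator in Step 4 goes back to Lions \cite{Lions}, and is paired with a fractional bound on the momentum in \cite{LZ} as well.

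\begin{lemma}\label{whole}
Let $(\rho,p,u)$ be admissible on $\R^d$ and satisfy \eqref{mom}, with $\rho,p,S,F$ supported in a ball $B$. Set $T=\int\tr\A+\|S\|_2+\|F\|_1$ and $U=\|u\|_{H^1}$. Then, for all $k>0$,
\begin{equation}\label{tail}
\int_{\{|u|>k\}}\mu\le C\,T\,(U+U^2)\,\frac{\log(2+k)}{k^2}.
\end{equation}
If \eqref{mass} also holds, with $j,H$ supported in $B$, then for every measurable set $E$
\begin{equation}\label{equi}
\int_E\tr\A\le C\,(T+\|j\|_2+\|H\|_1)\,(1+U^2)\,|E|^{\alpha},\qquad\alpha=\frac1{288}.
\end{equation}
The constant $C$ depends only on the radius of $B$.
\end{lemma}

\begin{proof}
It suffices to treat $d=3$. Indeed, if $d=2$, take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Multiply $\rho,p,S,j,H$ by $\chi(x_3)$, padding vectors and matrices with zeros. Replace $F$ by $(\chi F,\chi'p)$, and $u$ by $(u,0)$ times a cut-off in $x_3$ equal to $1$ on $[-1,1]$. This gives a three-dimensional solution with comparable norms.

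By mollification, any continuous function of $H^1_{\rm loc}$ can be used as a test function.

\step{Step 1: mass of balls.}
Test \eqref{mom} with $\varphi(y)=(y-x)/(r^2+|y-x|^2)^{1/2}$. The matrix $\nabla\varphi$ is symmetric and nonnegative, and $\nabla\varphi\ge cr^{-1}I$ on $B(x,r)$. Moreover $|\varphi|\le1$ and $|\nabla\varphi|\lesssim|y-x|^{-1}$, which is bounded in $L^2(B)$. Thus
\begin{equation}\label{morrey}
\int_{B(x,r)}\tr\A\lesssim Tr\qquad(x\in\R^3,\ r>0).
\end{equation}

\step{Step 2: the pressure is spread out.}
We claim that
\begin{equation}\label{corr}
\iint_{|x-y|<r}p(x)p(y)\,dx\,dy\lesssim T^2r^{5/4}\qquad(0<r\le1).
\end{equation}
Let $0<r\le2$. Testing \eqref{mom} with $\max(-1,\min(1,(y_i-t)/r))\,e_i$ gives
\begin{equation}\label{slab}
\int_{\{|y_i-t|<r\}}(\A_{ii}+|S|)\lesssim Tr^{1/2}\qquad(t\in\R,\ i=1,2).
\end{equation}
Let $\vartheta\ge0$ be a mollifier supported in the unit disc and positive on the closed disc of radius $1/2$, and let $\vartheta_r=r^{-2}\vartheta(\cdot/r)$. For a function $Y$ on $\R^3$, put
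\[
\bar Y(x_1,x_2)=\int_{\R^3}\vartheta_r(x_1-y_1,x_2-y_2)\,Y(y)\,dy .
\]
For vectors and matrices we keep only the indices $1$ and $2$. The $2\times2$ matrix $Q=\bar\A-\bar S$ is smooth and compactly supported, and $\dive Q=\bar F$. We have $\|\bar\A\|_1+\|\bar S\|_2+\|\bar F\|_1\lesssim T$. By \eqref{slab} and the positivity of $\bar\A$, we have $\|\bar\A\|_\infty\lesssim Tr^{-3/2}$, so $\|\bar\A\|_2\lesssim Tr^{-3/4}$. Also, for each $x_2$,
\[
\int(\bar\A_{22}+|\bar S|)\,dx_1\lesssim Tr^{-1/2},\qquad\int\bar\A_{11}\,dx_1\lesssim Tr^{-1}.
\]
Since $\bar\A_{12}^2\le\bar\A_{11}\bar\A_{22}$, it follows that $\int(|Q_{12}|+|Q_{22}|)\,dx_1\lesssim Tr^{-3/4}$.

Let $\Psi$ and $\Gamma$ be the primitives of $Q_{22}$ and $\bar F_2$ with respect to $x_1$ that vanish at $-\infty$. The second row of $\dive Q=\bar F$ gives $\partial_2\Psi=\Gamma-Q_{21}$. Multiplying the first row by $\Psi$, we find
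\[
\int\det Q=-\int\bar F_1\Psi-\int Q_{12}\Gamma\lesssim\|\bar F\|_1\sup_{x_2}\int(|Q_{12}|+|Q_{22}|)\,dx_1\lesssim T^2r^{-3/4}.
\]
As $\bar\A\ge\bar pI$, we obtain
\[
\int\bar p^{\,2}\le\int\det\bar\A\le\int\det Q+C\|\bar\A\|_2\|\bar S\|_2+C\|\bar S\|_2^2\lesssim T^2r^{-3/4}.
\]
Expanding the square shows that the left-hand side is at least $cr^{-2}\iint_{|x-y|<r/2}p(x)p(y)$. This proves \eqref{corr}.

\step{Step 3: proof of \eqref{tail}.}
Let $\nu=\mu\one_{\{k<|u|\le2k\}}$ and $X=\int\nu$. By duality between $\dot H^1$ and $\dot H^{-1}$,
\[
k^2X^2\le\Big(\int|u|\,\nu\Big)^2\lesssim U^2\iint\frac{\nu(x)\nu(y)}{|x-y|}\,dx\,dy .
\]
Fix $r\le1$ and split the double integral dyadically in $|x-y|$. By \eqref{morrey}, the part $|x-y|\ge r$ is at most $CXT(1+\log\frac1r)$. By \eqref{corr} and the inequality $\nu\le4k^2p$, the part $|x-y|<r$ is at most $Ck^4T^2r^{1/4}$. Therefore
\[
X\lesssim T\big(U^2k^{-2}(1+\log\tfrac1r)+Ukr^{1/8}\big).
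\]
The choice $r=(2+k)^{-24}$ bounds $X$ by the right-hand side of \eqref{tail}. We conclude by summing over the levels $2^ik$, $i\ge0$.

\step{Step 4: proof of \eqref{equi}.}
We now include $\|j\|_2+\|H\|_1$ in $T$, and we may assume $E\subset B$. Since $\rho|u|\le(p\mu)^{1/2}$, the Cauchy--Schwarz inequality, \eqref{morrey} and \eqref{corr} give
\[
\iint_{|x-y|<r}(\rho|u|)(x)\,(\rho|u|)(y)\,dx\,dy\lesssim T^2r^{9/8}\qquad(0<r\le1).
\]
The Bessel kernel of order $31/16$ is bounded by $C|x|^{-17/16}$, and $17/16<9/8$. Hence $\|\rho u\|_{H^{-31/32}}\lesssim T$.

Let $\mathcal R_{il}=\partial_i\partial_l\Delta^{-1}$. We use the commutator estimate of Coifman--Meyer type \cite[Theorem 10.28]{FN}: for $3<q<\infty$,
\[
\|z\,\mathcal R_{il}b-\mathcal R_{il}(zb)\|_{H^{1-3/q}(\R^3)}\le C_q\|z\|_{H^1(\R^3)}\|b\|_{q}.
\]
Take $b=\one_E$, $\varphi=\nabla\Delta^{-1}b$ and $\psi=\Delta^{-1}\dive(bu)$. With summation over repeated indices,
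\[
\rho\,u\otimes u:\nabla\varphi=\rho u_i\big(u_l\mathcal R_{il}b-\mathcal R_{il}(u_lb)\big)+\rho u\cdot\nabla\psi .
\]
We test \eqref{mom} with $\varphi$ and \eqref{mass} with $\psi$, and take $q=96$. This yields
\[
\int_Ep\lesssim T\big(U|E|^{1/96}+\|\nabla\varphi\|_2+\|\nabla\psi\|_2+\|\varphi\|_{L^\infty(B)}+\|\psi\|_{L^\infty(B)}\big).
\]
Here $\|\nabla\varphi\|_2+\|\varphi\|_{L^\infty(B)}\lesssim\|b\|_4=|E|^{1/4}$ and $\|\nabla\psi\|_2+\|\psi\|_{L^\infty(B)}\lesssim\|bu\|_4\lesssim U|E|^{1/12}$. Thus $\int_Ep\lesssim T(1+U)|E|^{1/96}$. Finally $\int_E\mu\le k^2\int_Ep+\int_{\{|u|>k\}}\mu$, and \eqref{equi} follows from \eqref{tail} with $k=|E|^{-\alpha}$.
\end{proof}

The next lemma concerns a ball in which the velocity is small in $H^1$. It shows that the kinetic energy is then small compared with the pressure, however large the pressure may be near the boundary of the ball. The barrier in the proof is of the kind used for the doubling property of adjoint solutions of elliptic equations \cite{FS}.

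\begin{lemma}\label{sub}
For each $\tau\in(0,\frac12)$ there are $\eta_\tau,C_\tau>0$ with the following property. Let $(\rho,p,u)$ be admissible and satisfy \eqref{mom} in $B=B(x_0,r)$, and set
\[
U^2=\fint_B(r^2|\nabla u|^2+|u|^2),\qquad V=\Big(\fint_B|S|^2\Big)^{1/2}+r\fint_B|F| .
\]
If $U\le\eta_\tau$, then
\[
\fint_{B(x_0,r/2)}\big(p+U^{-1/2}\mu\big)\le C_\tau\Big(\fint_{B(x_0,\tau r)}p+V\Big),
\]
where $U^{-1/2}\mu=0$ if $U=0$.
\end{lemma}

\begin{proof}
By scaling, $B$ is the unit ball. We assume $U\le1$ and let the constants depend on $\tau$. Put $\omega=1-|x|^2$, fix an integer $n\ge3/\tau^2$, and let
\[
Y=\int_B\omega^{n-1}\,\A x\cdot x,\qquad X=\int_B\omega^n\tr\A+Y+V<\infty .
\]
Testing \eqref{mom} with $-\omega^nx$ gives $2nY\le\int\omega^n(3p+\mu)+CV$. Since $\A x\cdot x\ge p|x|^2$, we also have $\int\omega^np\le\int_{B(0,\tau)}p+\tau^{-2}Y$. By the choice of $n$, these two inequalities imply
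\begin{equation}\label{barrier}
X\lesssim\int_{B(0,\tau)}p+V+\int_B\omega^n\mu .
\end{equation}
It is therefore enough to prove that $\int_B\omega^n\mu\lesssim U^{1/2}X$: for small $U$ the last term of \eqref{barrier} is then absorbed, and the lemma follows. We may assume $U>0$.

For $\ell=2^{-i}$, $i\ge0$, let $\Sigma_\ell=\{\ell/2<\omega\le\ell\}$. Let $\chi_\ell=\chi(\omega/\ell)$, where $\chi$ is a cut-off equal to $1$ on $[\frac12,1]$ and supported in $[\frac14,2]$. As $\A$ is nonnegative, $|\A x|^2\le(\tr\A)\,\A x\cdot x$, and so
\[
\int|\A\nabla\chi_\ell|\lesssim\ell^{-1}(\ell^{-n}X)^{1/2}(\ell^{1-n}X)^{1/2}=\ell^{-n-1/2}X .
\]
Hence, for the triple $(\chi_\ell\rho,\chi_\ell p,u)$ with the data \eqref{loc}, the quantity $T$ of Lemma \ref{whole} is at most $C\ell^{-n-1/2}X$. We extend $u$ to $\R^d$ with $\|u\|_{H^1}\lesssim U$. Note also that $\int_{\Sigma_\ell}p\lesssim\ell^{1-n}X$: this is clear for $\ell=1$, and otherwise $|x|^2\ge\frac12$ on $\Sigma_\ell$. Separating the sets $\{|u|\le k\}$ and $\{|u|>k\}$ and using \eqref{tail}, we get
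\[
\ell^n\int_{\Sigma_\ell}\mu\lesssim X\big(k^2\ell+\ell^{-1/2}Uk^{-2}\log(2+k)\big).
\]
For $k^2=U^{1/2}\ell^{-3/4}$ the right-hand side is at most $CXU^{1/2}\ell^{1/4}(1+\log\frac1\ell)$. Summing over $\ell$ completes the proof.
\end{proof}

We now turn to the domain $\Omega$. Let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. Since $\Omega$ is Lipschitz, $|\{\delta<t\}|\le Ct$, and the Hardy inequality $\|z/\delta\|_2\le C\|\nabla z\|_2$ holds on $H^1_0(\Omega)$. Moreover there are $\xi\in C_c^\infty(\R^d)^d$ and $\delta_0\in(0,\max\delta)$ such that
\begin{equation}\label{xi}
\xi\cdot\nabla\delta\ge1\quad\text{a.e. in }\{\delta<\delta_0\}.
\end{equation}
Indeed, near a boundary point, the axis $e$ of an interior cone satisfies $B(x+te,\delta(x)+ct)\subset\Omega$ for small $t>0$. Thus $e\cdot\nabla\delta\ge c$ there, and these directions can be glued with a partition of unity.

For the rest of the section we make the following assumption.

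\medskip
\noindent\textbf{(H)} The triple $(\rho,p,u)$ is admissible on $\Omega$, with $u\in H^1_0(\Omega)^d$. It satisfies \eqref{mom} and \eqref{mass} in $\Omega$, with $S,j,F\in L^2(\Omega)$ and $H=0$.
\medskip

\noindent Under (H), all functions of $H^1_0(\Omega)$ are admissible test functions. We set
\[
M=\int_\Omega p,\qquad\Lambda=1+\|\nabla u\|_2^2+\|S\|_2^2+\|j\|_2^2+\|F\|_1 .
\]

Lemma \ref{whole} cannot be applied to the extension by zero, because the force exerted by the wall is not known to be a bounded measure. We shall use instead a cut-off function adapted to the solution.

\begin{lemma}\label{cut}
There are $\eta_0,C_*>0$, depending only on $\Omega$, such that the following holds under \textup{(H)}. For each $\eta\in(0,\eta_0]$ there is $\zeta\in H^1_0(\Omega)$, $0\le\zeta\le1$, satisfying
\begin{align}
\int_\Omega(\tr\A+|S|+|j|)\,|\nabla\zeta|&\le C_\eta\Big(\int_\Omega\tr\A+\Lambda\Big),\label{cut1}\\
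\int_{\{\delta<t\}}(1-\zeta)\mu&\le C_*\eta^{1/2}\Big(\int_{\{\delta<2t\}}p+(t\Lambda)^{1/2}\Big)\qquad(t>0),\label{cut2}
\end{align}
where $C_\eta$ depends only on $\Omega$ and $\eta$.
\end{lemma}

\begin{proof}
Constants without a subscript depend only on $\Omega$, and $\eta\le1$. Fix $\kappa\in(0,\frac18]$ such that $\kappa(\|\xi\|_\infty+\|\nabla\xi\|_\infty\operatorname{diam}\Omega)\le\frac12$, and define
\[
\Av z(x)=\fint_{B(x,\kappa\delta(x))}z .
\]
Since $\delta$ is $1$-Lipschitz, Fubini's theorem gives, for $z,Y\ge0$,
\begin{equation}\label{fub}
c\int_\Omega z(x)\fint_{B(x,\kappa\delta(x)/2)}Y\,dx\le\int_\Omega Y\,\Av z\le C\int_\Omega z(x)\fint_{B(x,\delta(x)/4)}Y\,dx .
\end{equation}
In the same way, $\int_\Omega\fint_{B(x,b\delta(x))}Y\,dx\le C_b\int_\Omega Y$ for $0<b<1$.

\step{Step 1: good and bad points.}
Let $B_x=B(x,\delta(x)/2)$ and
\begin{gather*}
w=|\nabla u|^2+\frac{|u|^2}{\delta^2}+|S|^2+|j|^2+|F|,\\
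s(x)=\Big(\fint_{B_x}(|S|^2+|j|^2)\Big)^{1/2}+\delta(x)\fint_{B_x}|F| .
\end{gather*}
By the Hardy inequality, $\int w\lesssim\Lambda$. Define
\[
\good=\Big\{x\in\Omega:\ \delta(x)<\delta_0,\ \ \delta(x)^2\fint_{B_x}w<\eta^2\Big\},\qquad\bad=\Omega\setminus\good,
\]
and
\[
\zeta_b=\Big(1-\frac{16\operatorname{dist}(\cdot,\bad)}{\delta}\Big)^+,\qquad\bad'=\{\zeta_b>0\}.
\]
Then $\zeta_b=1$ on $\bad$ and $|\nabla\zeta_b|\le17\,\one_{\bad'}/\delta$. We claim that
\begin{equation}\label{small}
\int_\good s^2\lesssim\Lambda,\qquad\int_{\bad'}\delta^{-2}\lesssim\eta^{-2}\Lambda .
\end{equation}
The first bound holds because $s(x)^2\le4\fint_{B_x}w$ on $\good$. For the second, let $x\in\bad'$ and pick $y\in\bad$ with $|x-y|<\delta(x)/16$. Then $B_y\subset B(x,\frac34\delta(x))$. Hence either $\delta(x)\ge\delta_0/2$, or $\delta(x)^{-2}\lesssim\eta^{-2}\fint_{B(x,3\delta(x)/4)}w$. Integration gives the claim.

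\step{Step 2: the averaged pressure.}
Let $\vartheta\ge0$ be a mollifier supported in the unit ball of $\R^d$ and positive on the closed ball of radius $1/2$, and let $\vartheta_r=r^{-d}\vartheta(\cdot/r)$. Put
\[
P(x,r)=\int\vartheta_r(y-x)\,p(y)\,dy,\qquad\tilde p(x)=P\big(x,\tfrac12\kappa\delta(x)\big).
\]
Then $\fint_{B(x,\kappa\delta/4)}p\lesssim\tilde p(x)\lesssim\fint_{B(x,\kappa\delta/2)}p$. For $x\in\good$ and $\eta$ small, Lemma \ref{sub} applies in $B_x$ with $\tau=\kappa/2$ and $U\le\frac32\eta$. It gives
\begin{equation}\label{harn}
\fint_{B(x,\delta/4)}\mu\lesssim\eta^{1/2}(\tilde p+s),\qquad\fint_{B(x,\delta/4)}(\tr\A+|S|+|j|)\lesssim\tilde p+s\qquad\text{on }\good .
\end{equation}
We have $\partial_{x_i}P=-\int p\dive\varphi$ with $\varphi(y)=\vartheta_r(y-x)e_i$, and $\partial_rP=-\int p\dive\varphi$ with $\varphi(y)=\vartheta_r(y-x)(y-x)/r$. Testing \eqref{mom} with these fields yields
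\[
r|\nabla_{x,r}P|\lesssim\fint_{B(x,r)}(\mu+|S|+r|F|).
\]
Together with \eqref{harn}, this implies
\begin{equation}\label{gradp}
\delta|\nabla\tilde p|\lesssim\eta^{1/2}\tilde p+s\qquad\text{a.e. on }\good .
\end{equation}

\step{Step 3: definition of $\zeta$.}
Let
\[
\zeta_0=\frac{\zeta_b+\delta\tilde p}{1+\delta\tilde p},\qquad\zeta=\Av\zeta_0,\qquad W=\frac{(1-\zeta_b)\,\tilde p}{(1+\delta\tilde p)^2},\qquad Y=\int_\Omega W\tilde p .
\]
The function $\zeta_0$ is locally Lipschitz, takes its values in $[0,1]$, and equals $1$ on $\bad$. Since $\tilde p\in L^2$, $Y$ is finite. We have $\nabla\zeta_0=W\nabla\delta+\err$ with
\[
\err=\frac{(1-\zeta_b)\,\delta\nabla\tilde p}{(1+\delta\tilde p)^2}+\frac{\nabla\zeta_b}{1+\delta\tilde p}.
\]
Both $W$ and $\err$ vanish a.e. on $\bad$. On $\good$, Young's inequality and \eqref{gradp} give
\[
Ws\le\eta^{1/2}W\tilde p+\eta^{-1/2}s^2,\qquad|\err|(\tilde p+s)\lesssim\eta^{1/2}W\tilde p+Ws+s^2+\one_{\bad'}\delta^{-2}.
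\]
In view of \eqref{small}, we get
\begin{equation}\label{errs}
\int_\Omega\big(Ws+|\err|(\tilde p+s)\big)\le C\eta^{1/2}Y+C_\eta\Lambda .
\end{equation}

Differentiating $\zeta(x)=\fint_{B(0,1)}\zeta_0(x+\kappa\delta(x)y)\,dy$, we find
\[
\nabla\zeta(x)=\fint_{B(0,1)}\big[\nabla\zeta_0(z)+\kappa\,(y\cdot\nabla\zeta_0(z))\,\nabla\delta(x)\big]\,dy,\qquad z=x+\kappa\delta(x)y .
\]
By \eqref{xi} and the choice of $\kappa$, it follows that
\begin{equation}\label{sign}
|\nabla\zeta|\le2\,\Av(W+|\err|),\qquad\xi\cdot\nabla\zeta\ge\tfrac12\Av W-C\,\Av|\err| .
\end{equation}
Both $\zeta_0/\delta$ and $|\nabla\zeta_0|$ are bounded by $C(\tilde p+s\one_\good+\one_{\bad'}/\delta)$, which lies in $L^2$. Hence $\zeta/\delta$ and $\nabla\zeta$ lie in $L^2$, and so $\zeta\in H^1_0(\Omega)$.

\step{Step 4: the estimates.}
Testing \eqref{mom} with $\zeta\xi$ gives
\[
\int_\Omega p\,\xi\cdot\nabla\zeta\lesssim\int_\Omega(\mu+|S|)|\nabla\zeta|+\int_\Omega\tr\A+\Lambda .
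\]
We estimate both sides with \eqref{sign}, \eqref{fub}, \eqref{harn} and \eqref{errs}:
\begin{align*}
\int_\Omega p\,\xi\cdot\nabla\zeta&\ge cY-C\int_\Omega|\err|(\tilde p+s)\ge(c-C\eta^{1/2})Y-C_\eta\Lambda,\\
\int_\Omega(\mu+|S|)|\nabla\zeta|&\le C\int_\Omega(W+|\err|)(\eta^{1/2}\tilde p+s)\le C\eta^{1/2}Y+C_\eta\Lambda .
\end{align*}
If $\eta_0$ is small enough, we deduce $Y\le C\int\tr\A+C_\eta\Lambda$. By the same four inequalities, the left-hand side of \eqref{cut1} is at most $C\int(W+|\err|)(\tilde p+s)\le CY+C_\eta\Lambda$. This proves \eqref{cut1}.

Finally, $1-\zeta_0\le\one_\good$, so $1-\zeta\le\Av\one_{\good\cap\{\delta<9t/8\}}$ on $\{\delta<t\}$. By \eqref{fub} and \eqref{harn},
\[
\int_{\{\delta<t\}}(1-\zeta)\mu\lesssim\eta^{1/2}\int_{\good\cap\{\delta<9t/8\}}(\tilde p+s).
\]
Now \eqref{cut2} follows from Fubini's theorem, \eqref{small} and the bound $|\{\delta<t\}|\le Ct$.
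\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{key}
Let $\Omega$ be a bounded Lipschitz domain of $\R^d$, $d\in\{2,3\}$, and assume \textup{(H)}. Then
\begin{equation}\label{kin}
\int_\Omega\rho|u|^2\le C(\Omega)\,(1+M)\,\Lambda^{3/2}.
\end{equation}
Moreover, for an absolute exponent $q\in(1,\frac65]$,
\begin{equation}\label{high}
\|p\|_q+\big\|\rho|u|^2\big\|_q\le C ,
\end{equation}
where $C$ depends only on $\Omega$ and on upper bounds for $M$ and $\Lambda$.
\end{theorem}

\begin{proof}
Fix $\eta\le\eta_0$ such that $\|\xi\|_\infty C_*\eta^{1/2}\le\frac12$, and let $\zeta$ be given by Lemma \ref{cut}. Extended by zero, $(\zeta\rho,\zeta p,u)$ solves \eqref{mom} and \eqref{mass} in $\R^d$, with the data \eqref{loc}. Let $X=\int_\Omega\mu$. By \eqref{cut1}, Lemma \ref{whole} applies to this triple with $U\lesssim\Lambda^{1/2}$, and with $T$ and the norms of the data in \eqref{mass} bounded by $C(X+M+\Lambda)$.

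\step{Step 1: the kinetic energy.}
We use \eqref{cut2} with $t=\operatorname{diam}\Omega$, and \eqref{tail}:
\[
X\le C(M+\Lambda)+k^2M+C(X+M+\Lambda)\,\Lambda\,k^{-2}\log(2+k).
\]
Take $k^2=L\Lambda^{3/2}$. Then $\Lambda k^{-2}\log(2+k)\lesssim L^{-1}\log(2+L)$. For $L$ large, depending only on $\Omega$, the term $X$ on the right is absorbed. This proves \eqref{kin}. From now on the constants may depend on bounds for $M$ and $\Lambda$.

\step{Step 2: the boundary layer.}
Let $\Phi(t)=\int_{\{\delta<t\}}p$ and $0<t<\delta_0$. Testing \eqref{mom} with $\min(\delta,t)\,\xi$ and using \eqref{xi}, we get
\[
\Phi(t)\le\|\xi\|_\infty\int_{\{\delta<t\}}\mu+Ct^{1/2}.
\]
Write $\mu=(1-\zeta)\mu+\zeta\mu$, and apply \eqref{cut2} to the first part and \eqref{equi} to the second:
\[
\int_{\{\delta<t\}}\mu\le C_*\eta^{1/2}\Phi(2t)+Ct^\alpha .
\]
Thus $\Phi(t)\le\frac12\Phi(2t)+Ct^\alpha$. Since $\Phi\le M$ and $\alpha<1$, iteration gives $\Phi(t)\lesssim t^\alpha$. Therefore $\int_{\{\delta<t\}}\tr\A\lesssim t^\alpha$ for all $t>0$.

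\step{Step 3: higher integrability.}
For $t\le1$, apply \eqref{equi} after multiplication by the cut-off $\min(1,\delta/t)$. The norms of the data \eqref{loc} are then $O(1/t)$. With Step 2, this gives
\[
\int_E\tr\A\lesssim t^\alpha+t^{-1}|E|^\alpha\qquad(E\subset\Omega).
\]
For $|E|\le1$ we choose $t=|E|^{\alpha/2}$, and obtain $\int_E\tr\A\lesssim|E|^\beta$ with $\beta=\alpha^2/2$. The same bound holds for $|E|>1$, by Step 1. Taking for $E$ the level sets of $\tr\A$, we see that $\tr\A$ is bounded in weak $L^{1/(1-\beta)}$. Hence \eqref{high} holds for every $q\in(1,1/(1-\beta))$.
\end{proof}

\section{The numerical scheme}\label{s4}

Let $R\ge1$. The unknowns are $u\in W_h$ and $p\in L_h$ with $p\ge0$, and the density is
\[
\rho_K=\varrho(p_K),\qquad\varrho(t)=\min(t,R).
\]
For an internal face $\sigma=K|L$, we set
\[
\vs=|\sigma|\,u_\sigma\cdot n_{K,\sigma},\qquad\flux_{K,\sigma}=\vs^+\rho_K-\vs^-\rho_L,\qquad\hat u_\sigma=\tfrac12(\hat u_K+\hat u_L),
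\]
where $t^\pm=\max(\pm t,0)$. Thus $\flux_{K,\sigma}=-\flux_{L,\sigma}$. On a boundary face of $K$ we set $\flux_{K,\sigma}=0$ and $\hat u_\sigma=\hat u_K$. The scheme is
\begin{subequations}\label{sch}
\begin{align}
&\Rey\,c_h(u,v)+a_h(u,v)-\int_\Omega p\dive_hv=\int_\Omega(f+\rho g)\cdot v\qquad\forall v\in W_h,\label{sch1}\\
&\sum_{\sigma\subset\partial K}\flux_{K,\sigma}=0\qquad\forall K\in\mesh,\label{sch2}\\
&\int_\Omega p=M,\label{sch3}
\end{align}
\end{subequations}
where
\begin{align*}
a_h(u,v)&=\int_\Omega(\nabla_hu:\nabla_hv+\lambda\dive_hu\,\dive_hv),\\
c_h(u,v)&=\sum_{\sigma=K|L}\flux_{K,\sigma}\,\hat u_\sigma\cdot(\hat v_K-\hat v_L).
\end{align*}
In a sum over $\sigma=K|L$, each internal face is counted once. The convection operator acts on cell averages, as in \cite{Karper}, here with a centred choice of $\hat u_\sigma$.

\begin{remark}
If $\max p\le R$, then $\rho=p$, and \eqref{sch} is the plain upwind scheme with the exact mass constraint. In general $\int\rho\le M$, and the defect will be shown to vanish in the limit. Related devices are used for the continuous problem: see \cite{MP} for a cut-off of the density, and \cite{Lions,FJ} for a constraint on the integral of the pressure.
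\end{remark}

\section{Discrete solutions and a priori estimates}\label{s5}

We write $N=\|u\|_{1,b}$ and, with the convention $0/0=0$,
\[
\mathcal D=\sum_{\sigma=K|L}|\vs|\,\frac{(\rho_K-\rho_L)^2}{\max(\rho_K,\rho_L)} .
\]

\begin{theorem}\label{solv}
Problem \eqref{sch} has a solution. Every solution satisfies
\begin{equation}\label{energy}
a_h(u,u)+\tfrac12\mathcal D\le\int_\Omega(f+\rho g)\cdot u,
\end{equation}
and consequently
\begin{equation}\label{crude}
N+\mathcal D^{1/2}\lesssim1+\|\rho\|_{6/5}\lesssim R^{1/6}.
\end{equation}
\end{theorem}

\begin{proof}
When \eqref{sch2} holds, $c_h(u,v)$ coincides with the skew-symmetric form
\[
c^s_\flux(u,v)=\frac12\sum_{\sigma=K|L}\flux_{K,\sigma}(\hat u_L\cdot\hat v_K-\hat u_K\cdot\hat v_L),
\]
because their difference is $\frac12\sum_K\hat u_K\cdot\hat v_K\sum_{\sigma\subset\partial K}\flux_{K,\sigma}$.

Let $\mathcal P=\{p\in L_h:p\ge0,\ \int p=M\}$. Given $(p,u)\in\mathcal P\times W_h$, compute $\rho$ and the fluxes $\flux$. Let $u'$ solve the linear coercive problem obtained from \eqref{sch1} by replacing $c_h$ with $c^s_\flux$. Since $\mathcal P$ is compact, $u'$ lies in a closed ball $\mathcal U$ independent of $(p,u)$. Define
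\[
p_K'=p_K-\frac{\varepsilon}{|K|}\sum_{\sigma\subset\partial K}\flux_{K,\sigma}.
\]
As $0\le\rho\le p$, a sufficiently small $\varepsilon>0$ ensures that $p'\in\mathcal P$ for all $(p,u)\in\mathcal P\times\mathcal U$. By Brouwer's theorem, the map $(p,u)\mapsto(p',u')$ has a fixed point, and this point solves \eqref{sch}.

Now take any solution and choose $v=u$ in \eqref{sch1}. Since $c_h(u,u)=0$, \eqref{energy} follows once we show that $\int p\dive_hu\le-\frac12\mathcal D$. Orient each face $\sigma=K|L$ so that $\vs\ge0$. Let $\mathcal H(t)=\int_1^tds/\varrho(s)$ for $t>0$, and $\mathcal H(0)=0$. Multiplying \eqref{sch2} by $\mathcal H(p_K)$ and summing, we can write
\[
-\int_\Omega p\dive_hu=\sum_{\sigma=K|L}\vs\big[\rho_K(\mathcal H(p_K)-\mathcal H(p_L))-(p_K-p_L)\big].
\]
Consider a face with $\vs>0$. If $p_K=0$, the bracket equals $p_L\ge\rho_L$. If $p_K>0$, then $p_L>0$; otherwise $L$ would have a positive inflow and no outflow, contrary to \eqref{sch2}. In that case, as $\varrho$ is nondecreasing and $1$-Lipschitz, the bracket equals
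\[
\int_{p_L}^{p_K}\frac{\rho_K-\varrho(s)}{\varrho(s)}\,ds\ge\frac{(\rho_K-\rho_L)^2}{2\max(\rho_K,\rho_L)} .
\]
This proves \eqref{energy}. Finally, \eqref{crude} follows from $\|u\|_6\lesssim N$ and $\|\rho\|_{6/5}\le M^{5/6}R^{1/6}$.
\end{proof}

To apply Section \ref{s3}, we show that a discrete solution solves the continuous equations up to small errors in $H^{-1}$. The jumps of the density are controlled by the upwind dissipation $\mathcal D$, as in \cite{KK}.

\begin{lemma}\label{cons}
Assume $hR^6\le1$. Let $(u,p)$ solve \eqref{sch}, and let $\tilde u$ be given by Lemma \ref{comp}. There are $S_0\in L^2(\Omega)^{d\times d}$ and $j\in L^2(\Omega)^d$, with $\|S_0\|_2+\|j\|_2\lesssim(hR^6)^{1/5}$, such that for all $\varphi\in H^1_0(\Omega)^d$ and $\psi\in H^1(\Omega)$,
\begin{gather}
\int_\Omega\big(\nabla_hu+\lambda(\dive_hu)I+S_0-\Rey\,\rho\,\tilde u\otimes\tilde u-pI\big):\nabla\varphi=\int_\Omega(f+\rho g)\cdot\varphi,\label{cons1}\\
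\int_\Omega\rho\tilde u\cdot\nabla\psi=\int_\Omega j\cdot\nabla\psi .\label{cons2}
\end{gather}
\end{lemma}

\begin{proof}
Let $v=r_h\varphi$. Its face means $v_\sigma$ are those of $\varphi$, and $|\hat v_K-v_\sigma|\le h_K\fint_K|\nabla\varphi|$ by \eqref{rh}. We use the conservativity of the fluxes, the divergence theorem on each cell, and the identity $\sum_{\sigma\subset\partial K}|\sigma|n_{K,\sigma}=0$. They give
\begin{multline*}
c_h(u,v)+\int_\Omega\rho\,\hat u\otimes\hat u:\nabla\varphi\\
=\sum_K\sum_{\sigma\subset\partial K}\big[\flux_{K,\sigma}\hat u_\sigma-|\sigma|\rho_K(\hat u_K\cdot n_{K,\sigma})\hat u_K\big]\cdot(\hat v_K-v_\sigma).
\end{multline*}
Define $J\in L_h$ by $J_K=\max_{\sigma=K|L}|u_\sigma\cdot n_{K,\sigma}|\,|\rho_K-\rho_L|$. Then
\[
\big|\flux_{K,\sigma}-|\sigma|\rho_K\hat u_K\cdot n_{K,\sigma}\big|\le|\sigma|(J_K+\rho_KG_K),\qquad|\hat u_\sigma-\hat u_K|\le G_K .
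\]
Hence
\begin{equation}\label{e1}
\Big|c_h(u,v)+\int_\Omega\rho\,\hat u\otimes\hat u:\nabla\varphi\Big|\lesssim\int_\Omega a\,(J+\rho G)\,|\nabla\varphi| .
\end{equation}
Next, multiply \eqref{sch2} by $\fint_Kr_h\psi$ and sum over $K$. The same computation, with $\hat u_\sigma$ replaced by $1$, gives
\begin{equation}\label{e2}
\Big|\int_\Omega\rho\hat u\cdot\nabla\psi\Big|\lesssim\int_\Omega(J+\rho G)\,|\nabla\psi| .
\end{equation}

Let $J'_K=\max_{\sigma=K|L}|u_\sigma\cdot n_{K,\sigma}|(\rho_K-\rho_L)^2$. By \eqref{crude}, $\int J'\lesssim hR\mathcal D\lesssim hR^{4/3}$. Since $J^2\le aJ'$ and $J\le Ra$, we have $a^2J^2\le R^{6/5}a^{18/5}(J')^{2/5}$. H\"older's inequality, \eqref{tilde} and \eqref{crude} then give
\[
\|aJ\|_2^2\le R^{6/5}\|a\|_6^{18/5}\Big(\int_\Omega J'\Big)^{2/5}\lesssim h^{2/5}R^{7/3}\le(hR^6)^{2/5}.
\]
Similarly,
\[
\|a\rho G\|_2+\|\rho(\hat u\otimes\hat u-\tilde u\otimes\tilde u)\|_2+\|\rho(\hat u-\tilde u)\|_2\lesssim Rh^{1/2}(1+N)^2\lesssim(hR^6)^{1/2}.
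\]
By \eqref{rh}, the viscous and pressure terms of \eqref{sch1} are unchanged when $v$ is replaced by $\varphi$, and
\[
\Big|\int_\Omega(f+\rho g)\cdot(v-\varphi)\Big|\lesssim Rh\|\nabla\varphi\|_2 .
\]
As $a\ge1$, all the errors are bounded by $C(hR^6)^{1/5}$ times $\|\nabla\varphi\|_2$ or $\|\nabla\psi\|_2$. The Riesz representation theorem provides $S_0$ and $j$.
\end{proof}

\begin{theorem}\label{unif}
Assume $hR^6\le1$, and let $q>1$ be the exponent of Theorem \ref{key}. Every solution of \eqref{sch} satisfies
\begin{equation}\label{apriori}
\|u\|_{1,b}+\|p\|_q+\big\|\rho|\tilde u|^2\big\|_q\le C,
\end{equation}
where $C$ depends only on $\Omega$, $\theta_0$, $\Rey$, $\lambda$, $f$, $g$ and $M$.
\end{theorem}

\begin{proof}
Suppose first that $\Rey>0$. By Lemma \ref{cons}, the triple $(\rho,p,\Rey^{1/2}\tilde u)$ satisfies (H) with $F=f+\rho g$. Since $\|F\|_1\le\|f\|_1+M\|g\|_\infty$, we have $\Lambda\lesssim1+N^2$. Thus \eqref{kin} gives $\int\rho|\tilde u|^2\lesssim(1+N)^3$. By \eqref{energy} and \eqref{tilde},
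\[
N^2\lesssim N+\Big(M\int_\Omega\rho|\tilde u|^2\Big)^{1/2}+R\|u-\tilde u\|_1\lesssim(1+N)^{3/2}.
\]
Hence $N$ and $\Lambda$ are bounded, and \eqref{high} gives the rest of \eqref{apriori}.

Suppose now that $\Rey=0$. Take $v=r_h\varphi$ in \eqref{sch1}. By \eqref{rh}, \eqref{tilde} and the first inequality of \eqref{crude}, we get $\|\nabla p\|_{H^{-1}}\lesssim1+\|\rho\|_{6/5}$. The Ne\v cas inequality $\|p-\fint p\|_2\lesssim\|\nabla p\|_{H^{-1}}$ then yields
\[
\|p\|_2\lesssim1+\|\rho\|_{6/5}\le1+M^{2/3}\|p\|_2^{1/3}.
\]
So $\|p\|_2$, $N$ and $\mathcal D$ are bounded, and $\rho|\tilde u|^2$ is bounded in $L^{6/5}$.
\end{proof}

\section{Convergence analysis}\label{s6}

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a polygonal or polyhedral Lipschitz domain. Let $\Rey\ge0$, $\lambda\ge0$, $M>0$, $f\in L^2(\Omega)^d$ and $g\in L^\infty(\Omega)^d$. Consider meshes $\mesh_m$ with regularity $\theta_m\ge\theta_0>0$ and size $h_m$, and levels $R_m\ge1$, such that
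\[
R_m\to\infty,\qquad h_mR_m^6\to0 .
\]
Let $(u_m,p_m)$ be any solution of \eqref{sch} on $\mesh_m$, with density $\rho_m$, and let $q>1$ be the exponent of Theorem \ref{key}. Then, along a subsequence:
\begin{itemize}
\item $u_m\to\bar u$ strongly in $L^r(\Omega)^d$ for all $r<6$, and $\nabla_hu_m\rightharpoonup\nabla\bar u$ weakly in $L^2$;
\item $p_m\rightharpoonup\bar p$ and $\rho_m\rightharpoonup\bar p$ weakly in $L^q(\Omega)$, and $\|p_m-\rho_m\|_1\to0$;
\item $\rho_mu_m\otimes u_m\rightharpoonup\bar p\,\bar u\otimes\bar u$ weakly in $L^q$.
\end{itemize}
The limit is a weak solution of \eqref{pb}--\eqref{bc} in the following sense: $\bar u\in H^1_0(\Omega)^d$, $\bar p\ge0$, the functions $\bar p$ and $\bar p|\bar u|^2$ belong to $L^q(\Omega)$, and, for all $\varphi\in C_c^\infty(\Omega)^d$ and $\psi\in C^\infty(\R^d)$,
\begin{subequations}\label{weak}
\begin{gather}
\int_\Omega\big(\nabla\bar u+\lambda(\dive\bar u)I-\Rey\,\bar p\,\bar u\otimes\bar u-\bar pI\big):\nabla\varphi=\int_\Omega(f+\bar pg)\cdot\varphi,\label{w1}\\
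\int_\Omega\bar p\,\bar u\cdot\nabla\psi=0,\qquad\int_\Omega\bar p=M,\label{w2}\\
\int_\Omega\big(|\nabla\bar u|^2+\lambda(\dive\bar u)^2\big)\le\int_\Omega(f+\bar pg)\cdot\bar u .\label{w3}
\end{gather}
\end{subequations}
\end{theorem}

\begin{proof}
For large $m$, Lemma \ref{cons} and Theorem \ref{unif} apply. We extract subsequences without relabelling.

\step{Step 1: the limits.}
By \eqref{apriori} and \eqref{tilde}, $\tilde u_m$ converges to some $\bar u$ weakly in $H^1_0(\Omega)^d$, strongly in $L^r$ for $r<6$, and almost everywhere. The difference $u_m-\tilde u_m$ is bounded in $L^6$ and tends to zero in $L^2$. Hence $u_m\to\bar u$ in $L^r$ for $r<6$.

For a smooth compactly supported matrix field $\Psi$, the integral $\int(\nabla_hu_m:\Psi+u_m\cdot\dive\Psi)$ is a sum of jump terms, which is $O(h_m)$ by \cite[Lemma 2.4]{GHL}. Thus $\nabla_hu_m\rightharpoonup\nabla\bar u$ in $L^2$.

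By \eqref{apriori}, $p_m\rightharpoonup\bar p$ in $L^q$, with $\bar p\ge0$ and $\int\bar p=M$. Moreover
\[
\|p_m-\rho_m\|_1\le\int_{\{p_m>R_m\}}p_m\le R_m^{1-q}\|p_m\|_q^q\longrightarrow0,
\]
so that $\rho_m\rightharpoonup\bar p$ in $L^q$.

\step{Step 2: the nonlinear terms.}
The sequences $\rho_m\tilde u_m$ and $\rho_m\tilde u_m\otimes\tilde u_m$ are bounded in $L^q$, so we may assume that they converge weakly. By Egorov's theorem, $\Omega$ is, up to a null set, a countable union of sets on which $\bar u$ is bounded and $\tilde u_m\to\bar u$ uniformly. On each such set the weak limits are $\bar p\,\bar u$ and $\bar p\,\bar u\otimes\bar u$. They therefore have these values almost everywhere in $\Omega$. By \eqref{tilde}, replacing $\tilde u_m$ by $u_m$ changes the two products by $O(R_mh_m^{1/2})$ in $L^2$, which tends to zero.

\step{Step 3: the equations.}
The errors $S_0$ and $j$ of Lemma \ref{cons} tend to zero in $L^2$. By Steps 1 and 2 we may pass to the limit in \eqref{cons1} and \eqref{cons2}, which gives \eqref{w1} and \eqref{w2}. Inequality \eqref{w3} follows from \eqref{energy} by weak lower semicontinuity.
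\end{proof}

\begin{remark}[Creeping flows]\label{stokes}
If $\Rey=0$, Theorem \ref{main} also holds with $R_m=+\infty$ and $h_m\to0$, that is, for the scheme with neither truncation nor stabilization. Indeed, the existence proof, \eqref{energy}, \eqref{e2} and the case $\Rey=0$ of Theorem \ref{unif} do not use that $R$ is finite. Hence $\|p\|_2$, $N$ and $\mathcal D$ are bounded. Let $\rho^*_K$ be the maximum of $\rho$ over $K$ and its neighbours. Then
\[
\int_\Omega J\lesssim(h\mathcal D)^{1/2}\Big(\int_\Omega a\rho^*\Big)^{1/2}\lesssim h^{1/2},\qquad\int_\Omega\rho G\lesssim h .
\]
So the right-hand side of \eqref{e2} tends to zero for smooth $\psi$. The momentum equation is linear, and we pass to the limit in it with $v=r_h\varphi$. For the Bernardi--Raugel element, convergence without stabilization is proved in \cite{AGGLM}.
\end{remark}

Since Theorem \ref{key} does not require a polyhedral boundary, a variant of the scheme yields solutions in general domains.

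\begin{corollary}\label{exist}
Let $\Omega$ be any bounded Lipschitz domain of $\R^d$, $d\in\{2,3\}$. For all data as in Theorem \ref{main}, problem \eqref{pb}--\eqref{bc} has a weak solution in the sense of that theorem.
\end{corollary}

\begin{proof}
Take a regular sequence of meshes of a cube containing $\overline\Omega$, and keep only the cells whose interior meets $\Omega$. Faces that are not shared by two such cells are treated as boundary faces. Functions of $H^1_0(\Omega)$ are extended by zero, so they vanish on these faces.

We look for $\tilde u\in H^1_0(\Omega)^d$ and a piecewise constant $p\ge0$ such that, with $u=r_h\tilde u$, equations \eqref{sch2} and \eqref{sch3} hold, together with
\[
\Rey\,c_h(u,r_h\varphi)+\int_\Omega\big(\nabla\tilde u+\lambda(\dive\tilde u)I-pI\big):\nabla\varphi=\int_\Omega(f+\rho g)\cdot\varphi
\]
for all $\varphi\in H^1_0(\Omega)^d$.

The fixed point argument of Theorem \ref{solv} applies to the pair $(p,u)$, with $u$ in the finite-dimensional space $r_h(H^1_0(\Omega)^d)$. There are two changes: $|K|$ is replaced by $|K\cap\Omega|$, and $u'$ is the image under $r_h$ of the solution of the linear coercive problem in $H^1_0(\Omega)^d$.

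Set $N=\|\nabla\tilde u\|_2$. Since $\int_\Omega p\dive\tilde u=\sum_{\sigma=K|L}\vs(p_K-p_L)$, estimate \eqref{energy} holds with $\tilde u$ in place of $u$, and \eqref{crude} follows. The bounds \eqref{tilde} hold on the union of the cells, by \eqref{rh} and the Sobolev--Poincar\'e inequality on each cell. These are the only properties used in Lemma \ref{cons}, provided that $\psi$ is first extended to $\R^d$ with control of $\|\nabla\psi\|_2$. That lemma therefore holds with $\nabla\tilde u$ in place of $\nabla_hu$, and the proofs of Theorems \ref{unif} and \ref{main} apply with the same replacement.
\end{proof}

\section{Discussion}

Theorem \ref{main} removes the restriction to creeping flows from the convergence theorem of \cite{GHL}, and it reaches the exponent $\gamma=1$ in three dimensions. The underlying estimate, Theorem \ref{key}, uses only the positivity of the momentum flux, the inequality $\rho\le p$, the two balance equations, and $L^2$ bounds on the velocity gradient and the stress. It should therefore apply to other discretizations for which an analogue of Lemma \ref{cons} is available.

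Several questions are left open. For $\Rey>0$, we have not proved convergence without the truncation. It is used to make the consistency errors small in $H^{-1}$, and we have not tried to optimize the condition $hR^6\to0$ or the exponent $q$. As in \cite{GHL}, the convergence holds along subsequences and is only weak for the pressure. This is enough for a linear equation of state, but we do not show that the limit is a renormalized solution of the mass balance. A nonlinear law would require the strong convergence of the density; for Crouzeix--Raviart elements, this is obtained in \cite{EGHL,PeSa} with the help of an artificial diffusion. Combining those arguments with the estimates of Section \ref{s3} is a natural way to approach the range $1<\gamma\le3/2$.

\end{document}
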